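# Exponential intersection tails above dimension two

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that every bounded degree graph of isoperimetric dimension greater than two carries a random infinite path whose number of intersections with an independent copy has an exponential tail. The bound on the dimension is optimal. It follows that a vertex transitive graph has exponential intersection tails if and only if it is transient. For such graphs, transience is also equivalent to the existence of an undetectable trail, and to spontaneous magnetization of the XY model at low temperature. The proof carries out, at every scale, the truncation to well separated sets that Miller and Peres used for the uncovered set of random walk.

## 1. Introduction

Let $G=(V,E)$ be an infinite connected graph of bounded degree and fix $o\in V$. Following Benjamini, Pemantle and Peres [3], say that $G$ has *exponential intersection tails* (EIT) if there are $\lambda>0$ and a probability measure $\mu$ on infinite self-avoiding paths from $o$ such that
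$$\iint e^{\lambda|S\cap S'|}\,d\mu(S)\,d\mu(S')<\infty. \tag{1.1}$$
Here $|S\cap S'|$ is the number of common vertices, which bounds the number of common edges used in [3]. A graph with EIT is transient, because the mean flow of the path has finite energy. It also has $p_c<1$, and it has transient percolation clusters for $p$ close to $1$ [3].

On $\mathbf Z^d$ with $d\ge4$, the oriented random walk satisfies (1.1), an observation of Kesten (see [8]). The case of $\mathbf Z^3$ requires the unpredictable paths of [3], which Häggström and Mossel [13] refined to treat wedges. Benjamini and Schramm [4] proved EIT for the Heisenberg group, which together with $\mathbf Z^3$ accounts for the transient groups of polynomial growth. For groups of exponential growth one can use the subperiodic trees of Lyons [16]. Each of these constructions needs coordinates or a large subtree, and a general group of intermediate growth offers neither. To our knowledge the following question has remained open:

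*Does every transient Cayley graph have EIT?*

The inequality $p_c<1$ has meanwhile been obtained by other means. Duminil-Copin, Goswami, Raoufi, Severo and Yadin [9] proved it in isoperimetric dimension greater than four, and Easo, Severo and Tassion [10] proved it for uniformly transient graphs. These arguments do not produce a measure satisfying (1.1).

We answer the question without using any symmetry. Write $\partial A$ for the edge boundary of $A\subset V$.

**Assumption 1.1 (Isoperimetry).** All degrees are at most $\Delta$, and there are $d>2$ and $c_0>0$ such that $|\partial A|\ge c_0|A|^{(d-1)/d}$ for every finite $A\subset V$.

It is classical that this assumption implies transience (see [22, 23]). Our main result upgrades the corresponding first moment bound on $|S\cap S'|$ to an exponential one.

**Theorem 1.2.** *If $G$ satisfies Assumption 1.1, then $G$ has EIT.*

**Remark 1.3.** The recurrent graph $\mathbf Z^2$ satisfies the inequality with $d=2$, so the condition $d>2$ cannot be relaxed.

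The moment (1.1) also controls a statistical test, studied in [2, 5]. Given a random infinite self-avoiding path $S$ from $o$, mark the vertices with independent signs that have mean $a$ on $S$ and mean $0$ elsewhere. Say that $G$ has an *undetectable trail* if, for some $a>0$ and some law of $S$, the law of this marking is absolutely continuous with respect to that of a uniform marking.

**Theorem 1.4.** *If $G$ is quasi-transitive, the following are equivalent: (1) $G$ is transient; (2) $G$ has EIT; (3) $G$ has an undetectable trail.*

A second application concerns the *XY model*. For finite $\Lambda\ni o$, let $\langle\cdot\rangle_{\Lambda,\beta}$ denote expectation for angles $(\theta_x)$ which vanish off $\Lambda$ and have density proportional to $\exp(\beta\sum\cos(\theta_x-\theta_y))$. The sum runs over the edges meeting $\Lambda$. The model is *magnetized* if $\inf_\Lambda\langle\cos\theta_o\rangle_{\Lambda,\beta}>0$.

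Magnetization occurs at large $\beta$ on $\mathbf Z^d$ for $d\ge3$ [11], and never on a recurrent graph [17, 18]. A converse for a volume-averaged notion of transience is argued in the physics literature [6]. Garban and Spencer [12], building on [1], showed how to derive long range order from path measures with exponential intersection tails. Their method and Theorem 1.2 give the following.

**Theorem 1.5.** *If $G$ satisfies Assumption 1.1, then $\inf_\Lambda\langle\cos\theta_o\rangle_{\Lambda,\beta}\ge1-C/\beta$ for all large $\beta$. On a quasi-transitive graph, the XY model is magnetized at some $\beta<\infty$ if and only if the graph is transient.*

Our proof gives more than (1.1). One of the two paths may be frozen, and the bound is uniform in the starting points.

**Theorem 1.6.** *Under Assumption 1.1 there are $\lambda=\lambda(\Delta,c_0,d)>0$, a family $\mathcal S$ of infinite self-avoiding paths, and for each $x\in V$ a probability measure $\mu_x$ on the paths of $\mathcal S$ starting at $x$, such that*
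$$\int e^{\lambda|S\cap S'|}\,d\mu_x(S')\le2\qquad\text{for all }x\in V,\ S\in\mathcal S.$$

### Outline

Simple random walk fails (1.1) even on $\mathbf Z^d$ with $d$ large, because two walks can fill the same ball at a cost subexponential in its volume [14]. Miller and Peres [21] met the same kind of obstruction when estimating the exponential moment of the intersection of two independent uncovered sets. They altered the law so that the random set is well separated. An independent copy then meets its points almost independently, and the moment becomes tractable. We follow this strategy. Since an infinite path produces clumps of all sizes, we have to truncate at every scale, and we have to show that the truncations do not trap the path.

We build a hierarchy of random moves, each a concatenation of moves from the level below. A move of level $j$ has length about $L_j$, and its endpoint is spread over about $L_j^d$ vertices. A move begun at such an endpoint meets a given move with probability at most about $L_j^{2-d}$, which is where $d>2$ enters. Diffusion would only spread the endpoint over $L_j^{d/2}$ vertices, so the moves need a drift.

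Section 2 lists examples. In Section 3 we extract drifts from the isoperimetric inequality, and in Section 4 we use them to pass from one scale to the next. The use of flows to accelerate a walk follows the lifted chains of Chen, Lovász and Pak [7], and the duality behind it is related to that of Leighton and Rao [15]. We need the additional property that each step is dominated by a fresh undrifted step. Section 5 performs the truncation and shows that all surviving moves are sparse. Section 6 bounds the exponential moment against a sparse set and proves the theorems. Section 7 lists some open questions.

## 2. Examples

**Transient quasi-transitive graphs.** By the theorems of Gromov and Trofimov, the balls of an infinite, connected, locally finite quasi-transitive graph satisfy either $|B(o,n)|\le Cn^2$ for all $n\geq1$ or $|B(o,n)|\ge cn^3$ for all $n$. In the first case the graph is recurrent. In the second, the inequality of Coulhon and Saloff-Coste gives Assumption 1.1 with $d=3$. See [23, Sections 4 and 5] for these facts. In particular, Theorem 1.2 applies to every group of intermediate growth.

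**Graphs without symmetry.** Assumption 1.1 is invariant under rough isometries of bounded degree graphs [23, Section 4]. It is also preserved by adding edges, provided the degrees stay bounded. It imposes no upper bound on volume growth and no Harnack inequality.

## 3. Preliminary estimates

Until the end of Section 6.1 we suppose that Assumption 1.1 holds. Decreasing $d$ if necessary, we take $d\le3$. The constants $c,C>0$ depend only on $\Delta,c_0,d$.

A *network* on $V$ consists of the following data.

- A set $\Gamma$ of *arcs*. Each arc $\gamma$ has a tail $\gamma^-\in V$ and a head $\gamma^+\in V$, which are exchanged by an involution $\gamma\mapsto\bar\gamma$. Each vertex is the tail of finitely many arcs. Loops and parallel arcs are allowed.
- Weights $M(\gamma)=M(\bar\gamma)>0$ such that $\pi(x):=\sum_{\gamma^-=x}M(\gamma)\in[\frac12,2\Delta]$. We write $P^x=M/\pi(x)$ for the resulting law on arcs with tail $x$, and $K(x,y)=P^x(\gamma^+=y)$.
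- A symmetric relation of *compatibility* between arcs with a common tail. For every $\gamma$ with tail $x$, the arcs incompatible with $\gamma$ must have $P^x$-measure at most $1/20$.

A *string* is a sequence $\sigma=(\gamma_1,\dots,\gamma_T)$ in which $\gamma_t^+=\gamma_{t+1}^-$ and $\bar\gamma_t$ is compatible with $\gamma_{t+1}$. Its tail is $\sigma^-=\gamma_1^-$, its head is $\sigma^+=\gamma_T^+$, and its reversal is $\bar\sigma=(\bar\gamma_T,\dots,\bar\gamma_1)$.

For a measure $N$ on arcs or strings and a pseudometric $D$ on $V$, put
$$N[D]=\sum_\sigma N(\sigma)D(\sigma^-,\sigma^+).$$
Let $D_f(x,y)=|f(x)-f(y)|$ and $D_A=D_{\mathbf 1_A}$. The *profile* of the network is
$$\phi(k)=\inf\{M[D_A]/|A|:1\le|A|\le2^k\},\qquad k\ge1.$$
Taking $A$ to be a singleton shows that $\phi(k)\le4\Delta$.

The first lemma lets us avoid incompatible pairs without changing marginals.

**Lemma 3.1.** *Let $\mu,\nu\le2P^x$ be probability measures. They have a coupling $J\le\frac54\mu\otimes\nu$ supported on compatible pairs.*

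*Proof.* By the max-flow min-cut theorem, it suffices to show that the compatible pairs in any product $A\times B$ have $\frac54\mu\otimes\nu$-measure at least $a+b-1$, where $a=\mu(A)$ and $b=\nu(B)$. We may assume $\max(a,b)>1/2$. The incompatible pairs in $A\times B$ have $\mu\otimes\nu$-measure at most $\min(a,b)/10\le ab/5$. The measure in question is therefore at least $ab\ge a+b-1$. ∎

For each $x$, fix such a coupling $J_x$ of $P^x$ with itself, made symmetric by averaging with its transpose. The *free chain* on $\Gamma$ has kernel
$$Q(\gamma,\gamma')=J_x(\bar\gamma,\gamma')/P^x(\bar\gamma)\le\tfrac54P^x(\gamma'),\qquad x=\gamma^+=(\gamma')^-.$$
It preserves $M$ and satisfies
$$M(\gamma)Q(\gamma,\gamma')=M(\gamma')Q(\bar\gamma',\bar\gamma). \tag{3.1}$$
Let $W_n$ be the measure on strings of length $n$ obtained by running the free chain from the initial measure $M$. By (3.1) it is invariant under reversal.

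The next lemma is a version of Nash's argument for this chain.

**Lemma 3.2 (Spreading).** *If $n\ge Ck\phi(k)^{-2}$, then $Q^n(\gamma,\gamma')\le C2^{-k}M(\gamma')$ for all $\gamma,\gamma'$.*

*Proof.* Work in $\ell^2(M)$ and write $\phi=\phi(k)$. Let $Rf(\gamma)=f(\bar\gamma)$, let $\Pi$ be the projection onto functions of the tail, and let $J$ be the Markov operator defined by the couplings $J_x$. One step of the chain maps a density $f$ to $JRf$. We have $J\Pi=\Pi J=\Pi$. The operator $5\Pi-4J$ is symmetric and Markov, so $J$ has norm at most $1/4$ on $\ker\Pi$.

Let $f_t=f_t^\gamma$ be the density of $Q^t(\gamma,\cdot)$, so that $\|f_1\|^2\le3$. Put $u_t=\Pi Rf_t$ and $e_t=\|Rf_t-u_t\|$. Then
$$\|f_{t+1}\|^2\le\|f_t\|^2-\tfrac12e_t^2,\qquad\|f_{t+1}-u_t\|\le e_t. \tag{3.2}$$
Hence $\|Ru_t-u_{t+1}\|\le e_t+e_{t+1}$. The function $w=u_t+u_{t+1}\ge0$ depends only on the tail, and it satisfies
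$$\|Rw-w\|\le2(e_t+e_{t+1}),\qquad\sum_x\pi(x)w(x)=2,\qquad\|w\|^2\ge\|f_t\|^2-e_t^2.$$
The function $v=(w-2^{2-k})_+$ is supported on at most $2^k$ vertices. The coarea formula and Cauchy–Schwarz give
$$\phi\sum_xv(x)^2\le M[D_{v^2}]\le2\|Rw-w\|\,\|v\|.$$
Also $\|v\|^2\ge\|w\|^2-2^{4-k}$. Together with $\phi\le4\Delta$, these bounds yield
$$e_t^2+e_{t+1}^2\ge c\phi^2(\|f_t\|^2-2^{4-k}).$$
By (3.2), $\|f_t\|^2\le C2^{-k}$ once $t\ge Ck\phi^{-2}$. Finally, (3.1) gives $Q^{t+t'}(\gamma,\gamma')/M(\gamma')=\langle f_t^\gamma,Rf_{t'}^{\bar\gamma'}\rangle$, and we conclude by Cauchy–Schwarz. ∎

An *$m$-drift* is a function $b:\Gamma\to[-1,1]$ such that $b(\bar\gamma)=-b(\gamma)$ and
$$\Big|\sum_{\gamma^-=x}M(\gamma)b(\gamma)\Big|\le\frac1{2m}\qquad\text{for all }x.$$
Write $\nabla\psi(\gamma)=\psi(\gamma^+)-\psi(\gamma^-)$.

**Lemma 3.3 (Existence of drifts).** *Let $D=\sum_Aw_AD_A$ be a finite sum with $w_A>0$ and $1\le|A|\le2^k$. There are an $m$-drift $b$ and a finitely supported function $\psi$ with $D_\psi\le16D$ such that*
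$$\sum_\gamma M(\gamma)b(\gamma)\nabla\psi(\gamma)\ge\frac ck\min\Big\{\phi(k+2),\frac1m\Big\}\sum_Aw_A|A|.$$

The proof has three steps. We first replace the overlapping sets by functions with small disjoint supports, using a variant of the exponential shifts of [20]. We then combine these functions with random signs, and finally obtain $b$ by duality.

*Proof.* Let $Z$ be the union of the sets $A$. For $a\in\mathbf R^Z$ define
$$\Theta(a)_z=\big(a_z-\max(0,\max_{z'\ne z}a_{z'})\big)_+.$$
At most one coordinate of $\Theta(a)$ is nonzero, and each coordinate is $2$-Lipschitz for $\|\cdot\|_\infty$. Therefore
$$\|\Theta(a)-\Theta(a')\|_1\le4\|a-a'\|_\infty,\qquad\Theta\circ\Theta=\Theta. \tag{3.3}$$

*Step 1.* Put $w(x)=\sum_{A\ni x}w_A$, and for $z\in Z$ put
$$p_z(x)=\Big(\sum_{A\supset\{x,z\}}w_A-\tfrac12w(z)\Big)_+.$$
Then $D_{p_z}\le D$, and by Markov's inequality $p_z$ is supported on at most $2^{k+1}$ vertices. For $x\in Z$ we have $p_x(x)=w(x)/2$ and $\sum_zp_z(x)\le2^kw(x)$.

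Let $\xi_z$ be independent with $\mathbf P(\xi_z>t)=t^{-(k+3)}$ for $t\ge1$, and set
$$h(x)=\Theta\big((\min(\xi_z,4)\,p_z(x))_{z\in Z}\big).$$
Each coordinate $h_z$ is supported on at most $2^{k+1}$ vertices, and $\|h(x)-h(y)\|_1\le16D(x,y)$.

Fix $x\in Z$ and let $z^*$ maximize $\xi_zp_z(x)$. The maximum is at least $w(x)/2$. For all $t\ge0$ we have $\mathbf P(\xi_z>e^{1/(k+3)}t)\ge e^{-1}\mathbf P(\xi_z>t)$. Condition on the other variables and sum over $z$. This shows that, with probability at least $1/e$, the maximum exceeds every other value by a factor $e^{1/(k+3)}$. Moreover,
$$\mathbf P(\xi_{z^*}>4)\le\sum_z\min\Big\{\frac14,\frac{2p_z(x)}{w(x)}\Big\}^{k+3}\le4^{-k-2}2^{k+1}\le\frac1{16}.$$
Thus $\mathbf E\|h(x)\|_1\ge cw(x)/k$. Fix a realization for which
$$\sum_z\|h_z\|_1\ge\frac ck\sum_Aw_A|A|. \tag{3.4}$$

*Step 2.* On finitely supported functions consider the seminorm
$$\mathcal K(f)=\inf_g\big\{M[D_g]+m^{-1}\|f-g\|_1\big\},$$
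where $g$ is finitely supported. Let $\varphi=\min\{\phi(k+2),1/m\}$. If $|A|\le2^{k+1}$ and $B$ is finite, then either $|A\triangle B|\ge|A|/2$ or $|A|/2\le|B|\le2^{k+2}$. In both cases $M[D_B]+m^{-1}|A\triangle B|\ge\varphi|A|/2$. Integrating over level sets gives $\mathcal K(h_z)\ge\varphi\|h_z\|_1/2$.

Let $s=(s_z)$ be independent uniform signs and put $\psi^s=\sum_zs_zh_z$, so that $D_{\psi^s}\le16D$. For any finitely supported functions $g^s$, set $a_z(x)=\mathbf E[s_zg^s(x)]$. Then
$$\|a(x)-h(x)\|_\infty\le\mathbf E|g^s(x)-\psi^s(x)|,\qquad\|a(x)-a(y)\|_\infty\le\mathbf ED_{g^s}(x,y).$$
Use $x\mapsto\Theta(a(x))_z$ as a competitor in $\mathcal K(h_z)$ and sum over $z$. By (3.3), after optimizing the $g^s$,
$$\sum_z\mathcal K(h_z)\le4\,\mathbf E\mathcal K(\psi^s).$$
By (3.4), some $\psi=\psi^s$ therefore has $\mathcal K(\psi)\ge(c\varphi/k)\sum_Aw_A|A|$.

*Step 3.* By Hahn–Banach there is a linear functional $\mathcal L$ with $\mathcal L(\psi)=\mathcal K(\psi)$ and $|\mathcal L(g)|\le\min\{M[D_g],\|g\|_1/m\}$ for all finitely supported $g$. A second application, in $\ell^1(M)$, gives $\mathcal L(g)=\sum Mb\nabla g$ with $|b|\le1$. Replacing $b$ by its antisymmetric part does not change $\mathcal L$. The bound $|\mathcal L(\mathbf 1_x)|\le1/m$ then says that $b$ is an $m$-drift. ∎

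## 4. Acceleration

In this section we construct strings of length about $m$ whose profile is about $m$ times that of the network. Let $m\ge4$ be a power of two, and put
$$T^*=m(2+\log_2^2m),\qquad W=\tfrac12(W_m+W_{m+1}).$$
Stationarity and the triangle inequality give, for every pseudometric $D$,
$$M[D]\le W_{m+1}[D]+W_m[D]=2W[D]. \tag{4.1}$$

**Proposition 4.1.** *Let $0<\varepsilon<1$. There are a reversal invariant measure $\widetilde M\ge W$ on strings of length at most $T^*$, and laws $F^x$ of random strings with tail $x$, with the following properties.*

1. *If $|A|\le2^k$, then $\widetilde M[D_A]\ge c\varepsilon k^{-3}\min\{1,m\phi(k+2)\}|A|$.*
2. *On strings with tail $x$ we have $\widetilde M\le(1+\varepsilon)\pi(x)F^x$.*
3. *Under $F^x$ the arcs are adapted to a filtration $(\mathcal F_t)$ for which the length $T$ is a stopping time. Given $\mathcal F_0$, the arc $\gamma_1$ has law $P^x$. On $\{T>t\}$, the law of $\gamma_{t+1}$ given $\mathcal F_t$ is at most $3P^{\gamma_t^+}$. The string ends with $m/2$ steps of the free chain, begun at a stopping time.*
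4. *The matrix $\mathcal G(x,y)=F^x[\#\{t:\gamma_t^-=y\}]$ has row and column sums at most $Cm$.*
5. *Fix $T$, an index $t_0$ and an arc $\alpha$. On strings of length $T$ with $\gamma_{t_0}=\alpha$, the measure $\widetilde M$ is at most $mM(\alpha)$ times a mixture of laws of the following kind. The sequences $(\gamma_{t_0},\dots,\gamma_T)$ and $(\bar\gamma_{t_0},\dots,\bar\gamma_1)$ are independent, time-inhomogeneous Markov chains. Every transition out of an arc with head $y$ has law at most $3P^y$. One of the two chains ends with $m/2$ free steps.*

*Proof. Step 1: a chain with drift.* Let $b$ be an $m$-drift and put $M_b=(1+b/2)M$. Let $\pi^{\rm in}(x)$ and $\pi^{\rm out}(x)$ be the $M_b$-masses of the arcs with head $x$ and with tail $x$, and set $\pi^0(x)=\pi(x)-1/(2m)$. Both $\pi^{\rm in}-\pi^0$ and $\pi^{\rm out}-\pi^0$ lie in $[\frac1{4m},\frac3{4m}]$. On the arcs with tail $x$, the probability measures
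$$\nu^{\rm in}_x(\gamma)=M_b(\bar\gamma)/\pi^{\rm in}(x),\qquad\nu^{\rm out}_x(\gamma)=M_b(\gamma)/\pi^{\rm out}(x)$$
are at most $2P^x$. Let $J'_x$ couple them as in Lemma 3.1.

The set $\Omega$ of all such data $\omega=(b,(J'_x)_x)$ is compact in the product topology. It has an involution $\omega\mapsto\bar\omega$, which negates $b$ and transposes the couplings.

Define the *$\omega$-chain* as follows. At an arc $\gamma$ with head $x$, it is killed with probability $1-\pi^0(x)/\pi^{\rm in}(x)$, which lies in $[c/m,C/m]$. Otherwise it moves according to $J'_x(\bar\gamma,\cdot)/\nu^{\rm in}_x(\bar\gamma)\le3P^x$. Its substochastic kernel satisfies
$$M_b(\gamma)Q_\omega(\gamma,\gamma')=\pi^0(x)J'_x(\bar\gamma,\gamma')=M_b(\gamma')Q_{\bar\omega}(\bar\gamma',\bar\gamma). \tag{4.2}$$
The measure $B_\omega=M_b-M_bQ_\omega$ equals $(\pi^{\rm out}(x)-\pi^0(x))\nu^{\rm out}_x$ on the arcs with tail $x$. Hence
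$$cM_b/m\le B_\omega\le3M/m. \tag{4.3}$$

Let $N^\circ_\omega$ be the measure on strings obtained by running the $\omega$-chain from $B_\omega$ until it is killed. The ratio $B_\omega(\gamma)/M_b(\gamma)$ is the killing probability of the $\bar\omega$-chain at $\bar\gamma$. So (4.2) gives, for every $t\le n$,
$$N^\circ_\omega(\gamma_1,\dots,\gamma_n)=M_b(\gamma_t)\,\mathbf P_\omega(\gamma_t,\dots,\gamma_n)\,\mathbf P_{\bar\omega}(\bar\gamma_t,\dots,\bar\gamma_1). \tag{4.4}$$
Here $\mathbf P_\omega$ is the probability of a complete trajectory given its first arc.

We record three consequences of (4.4). First, the reversal of $N^\circ_\omega$ is $N^\circ_{\bar\omega}$. In particular, the marginals of both the first and the last arc are at most $3M/m$. Second, the occupation measure of $N^\circ_\omega$ is $M_b$. Telescoping along each string, we get for finitely supported $\psi$ that
$$N^\circ_\omega[D_\psi]\ge\sum M_b\nabla\psi=\tfrac12\sum Mb\nabla\psi. \tag{4.5}$$
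Third, the triangle inequality and the lower bound on the killing probability show that strings longer than $m\log_2^2m$ contribute to $N^\circ_\omega[D]$ at most
$$Ce^{-c\log_2^2m}M[D]\le CM[D]/m. \tag{4.6}$$

*Step 2: free ends.* Restrict $\frac m3N^\circ_\omega$ to strings of length at most $m\log_2^2m$, and call these strings *cores*. Extend each core outwards by $m$ free steps at each end. Denote the resulting measure by $N_\omega$. Its reversal is $N_{\bar\omega}$.

Each of the two added parts has marginal at most $W_m$. Given $D$ as in Lemma 3.3, use the drift provided there. The triangle inequality, (4.1), (4.5) and (4.6) give
$$N_\omega[D]+CW[D]\ge\frac ck\min\{1,m\phi(k+2)\}\sum_Aw_A|A|. \tag{4.7}$$

*Step 3: all sets at once.* For finite $A$, the quantity $N_\omega[D_A]$ is a finite sum and is continuous in $\omega$. Fix $k$ and finitely many sets of size at most $2^k$. For every choice of weights, (4.7) holds for some $\omega$. The separating hyperplane theorem therefore gives a probability measure $\mathbf p_k$ on $\Omega$ such that each of these sets satisfies
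$$\int N_\omega[D_A]\,d\mathbf p_k(\omega)+CW[D_A]\ge\frac ck\min\{1,m\phi(k+2)\}|A|.$$
By weak compactness, a single $\mathbf p_k$ works for all $A$ with $|A|\le2^k$.

Let $\mathbf p$ be the average of $\sum_{k\ge1}\mathbf p_k/(k(k+1))$ and its image under $\omega\mapsto\bar\omega$. Define
$$\widetilde M=W+\varepsilon\int N_\omega\,d\mathbf p(\omega).$$
This measure is reversal invariant and satisfies (1).

*Step 4: the laws $F^x$.* Sample $\gamma_1$ from $P^x$. With probability $1/(1+\varepsilon)$, continue freely to length $m$ or $m+1$, chosen by a fair coin. Otherwise sample $\omega$ from $\mathbf p$, take $m$ free steps, run the $\omega$-chain until it is killed, and take $m$ more free steps.

Let $\mathcal F_0$ contain the choice of case, the coin and $\omega$. Let $\mathcal F_t$ contain in addition the first $t$ arcs and the killing decisions made at them. Then (3) holds. Property (2) follows from $\frac m3B_\omega\le M$, after reversing the first $m$ steps by (3.1).

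The row sums in (4) equal $F^x[T]\le Cm$. For the column sums, start the procedure from the measure $M$. Each arc in the initial free part has marginal $M\le2M_b$. By (4.3), after $t$ further steps of the $\omega$-chain the marginal is at most $2(1-c/m)^tM_b$. These marginals sum to at most $CmM$. The killing probability is at most $C/m$, so the last arc of the core has marginal at most $CM$, and so does each later arc. This proves (4).

For $W$, property (5) follows from (3.1). For $N_\omega$ with $t_0$ in the core, it follows from (4.4) by dropping the killing and survival probabilities. If $t_0$ lies beyond the core, apply (4.4) at the last arc of the core. There $\frac m3M_b$ times the killing probability is at most $M$, and (3.1) moves this factor $M$ to position $t_0$. The case of $t_0$ before the core is symmetric. In every case, the longer of the two chains ends with $m/2$ free steps. ∎

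## 5. Truncation

We now iterate Proposition 4.1, deleting at each step the strings that come too close to themselves. The main estimate is that deletion remains unlikely after conditioning on any one arc of the string. This prevents the deleted strings from carrying most of the flux across some cut.

### 5.1. The hierarchy

For $j\ge0$ set
$$m_j=2^{j^2+2},\quad T_j=m_j(2+\log_2^2m_j),\quad L_j=\prod_{i<j}m_i,\quad\varepsilon_j=(j+10)^{-2},\quad\vartheta_j=\frac{1+\varepsilon_j}{1-\varepsilon_j}.$$
Then $\sum\varepsilon_j\le1/9$ and $\prod\vartheta_j\le3/2$. Since $\log L_j\asymp j^3$, the quantities $m_j$, $T_j$ and $e^{O(j\log j)}$ are all $L_j^{o(1)}$. Put
$$\kappa=(d-2)/10,\qquad r=\lceil1/\kappa\rceil.$$
A large integer $j_0$ will be chosen in terms of $\Delta,c_0,d$. All $o(1)$ terms refer to the limit in which the level tends to infinity. Neither they nor the constants depend on $j_0$.

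The network $(\Gamma_0,M_0)$ consists of the oriented edges of $G$ with unit weights. Given the network $(\Gamma_j,M_j)$, apply Proposition 4.1 with $m_j,\varepsilon_j$ to obtain $\widetilde M_j$, $F_j^x$ and $\mathcal G_j$. The arcs of level $j+1$ are the strings of positive $\widetilde M_j$-weight that survive the rules below, and $M_{j+1}$ is the restriction of $\widetilde M_j$ to them. Other objects attached to level $j$ also carry the subscript $j$.

Every arc traces a walk in $G$. Define its occupation function by $\ell_\gamma=\mathbf 1_{\gamma^-}+\mathbf 1_{\gamma^+}$ at level $0$, and by $\ell_\sigma=\sum_t\ell_{\gamma_t}$ at higher levels. Thus $\ell_{\bar\gamma}=\ell_\gamma$. Define matrices indexed by $V$ by
$$U_0(x,z)=P_0^x[\ell_\gamma(z)],\qquad U_{j+1}=10\,\mathcal G_jU_j,\qquad H_j=K_jU_j.$$
We will see that $H_j(u,z)$ bounds the expected number of visits to $z$ by the second of two successive arcs of level $j$ started from $u$.

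For $i\le j$ and $u\in V$, an arc $\gamma\in\Gamma_j$ *meets* $(i,u)$ if $H_i\ell_\gamma(u)>L_j^{-\kappa}$. The index $i$ is *low for $j$* if $L_i\le L_j^\kappa$. Two arcs of level $j$ *collide* if they meet a common pair $(i,u)$ with $i$ low for $j$. Put
$$\zeta_j(\gamma,x)=P_j^x(\gamma'\text{ collides with }\gamma),$$
$$q^j_{i,u}(x)=L_j^\kappa\sum_zH_i(u,z)U_j(x,z),\qquad\chi_j(x,y)=\sum_{i\text{ low for }j}\ \sum_uq^j_{i,u}(x)\,q^j_{i,u}(y).$$

A string $\sigma=(\gamma_1,\dots,\gamma_T)$ of arcs of level $j$ is deleted in any of the following cases. Rule (R1) applies when $j\ge j_0-1$, and the other rules apply when $j\ge j_0$.

- **(R1)** $\chi_{j+1}(\sigma^-,\sigma^+)>L_{j+1}^{-2\kappa}$.
- **(R2)** Two arcs $\gamma_s,\gamma_t$ with $|s-t|\ge2$ collide.
- **(R3)** $\zeta_j(\gamma_s,\sigma^+)>L_j^{-\kappa}$ for some $s<T$, or $\zeta_j(\gamma_s,\sigma^-)>L_j^{-\kappa}$ for some $s>1$.
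- **(R4)** For some $i\le j$ and $u\in V$, the arc $\gamma_t$ meets $(i,u)$ for more than $4r$ indices $t$.

The rules are invariant under reversal. Rule (R1) is not circular, because $\chi_{j+1}$ involves only $U_{j+1}$ and the $H_i$ with $i\le j$.

At levels $j\le j_0$, all arcs with a common tail are compatible. For $j\ge j_0$, two arcs $\sigma=(\gamma_s)$ and $\sigma'=(\gamma'_t)$ of level $j+1$ with a common tail are compatible if both of the following hold:

- $\gamma_1$ and $\gamma_1'$ are compatible;
- $\gamma_s$ and $\gamma_t'$ do not collide whenever $(s,t)\ne(1,1)$.

### 5.2. The cost of deletion

We prove by induction that every level is a network and that
$$\sum_{\sigma\text{ deleted}}\widetilde M_j(\sigma)\,\#\{t:\gamma_t=\alpha\}\le\varepsilon_jM_j(\alpha)\qquad\text{for all }\alpha\in\Gamma_j. \tag{5.1}$$
When (5.1) holds at step $j$, Proposition 4.1 gives
$$1-\varepsilon_j\le\pi_{j+1}/\pi_j\le1+\varepsilon_j,\qquad P^x_{j+1}\le\vartheta_jF_j^x. \tag{5.2}$$
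The triangle inequality and (4.1) then also give
$$M_{j+1}[D_A]\ge\widetilde M_j[D_A]-\varepsilon_jM_j[D_A]\ge\tfrac12\widetilde M_j[D_A]. \tag{5.3}$$

In the next three lemmas, we assume that levels $0,\dots,j$ are networks and that (5.1) holds at all steps before $j$. We write $L=L_j$.

**Lemma 5.1.** *The row and column sums of $U_i$ for $i\le j+1$, and of $H_i$ for $i\le j$, are at most $C^{i+1}L_i$. Moreover $P_j^x[\ell_\gamma(z)]\le U_j(x,z)$, and for arcs of level $j$,*
$$\|\ell_\gamma\|_1\le L^{1+o(1)},\qquad Q_j^{m_j/2}(\gamma,\gamma')\le L^{-d+o(1)}M_j(\gamma'),\qquad K_j(x,y)\le L^{-d+o(1)}.$$

*Proof.* The row and column sums are bounded by Proposition 4.1(4) and the reversibility of $K_i$. The occupation bound follows inductively from (5.2) and Proposition 4.1(3). Also $\|\ell_\gamma\|_1\le2\prod_{i<j}T_i=L^{1+o(1)}$.

By (5.3) and Proposition 4.1(1), for $i<j$,
$$\phi_{i+1}(k)\ge c\varepsilon_ik^{-3}\min\{1,m_i\phi_i(k+2)\}.$$
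Iterating this inequality gives
$$\phi_j(k)\ge\big(c\varepsilon_j(k+2j)^{-3}\big)^j\min\{1,L\phi_0(k+2j)\}.$$
Assumption 1.1 gives $\phi_0(k)\ge c_02^{-k/d}$. For $k=\lfloor d\log_2L\rfloor-2j$ we thus have $\phi_j(k)\ge e^{-O(j\log j)}$. Hence $Ck\phi_j(k)^{-2}\le m_j/2$ for large $j$, and Lemma 3.2 gives the bound on $Q_j^{m_j/2}$. The same bound at level $j-1$, together with (5.2) and Proposition 4.1(3), gives the bound on $K_j$. ∎

By Markov's inequality, $P_j^x(\gamma\text{ meets }(i,u))\le q^j_{i,u}(x)$. Consequently $\chi_j(x,y)$ bounds the probability that independent arcs from $x$ and $y$ collide. Lemma 5.1 also gives, for $i\le j$ and $\gamma\in\Gamma_j$,
$$\#\{u:\gamma\text{ meets }(i,u)\},\quad\sum_xq^j_{i,u}(x),\quad\sum_uq^j_{i,u}(x)\ \le\ L_iL^{1+\kappa+o(1)}. \tag{5.4}$$
Summing over low indices, and arguing in the same way at level $j+1$, we obtain
$$\sum_x\zeta_j(\gamma,x)\le L^{2+4\kappa+o(1)},\qquad\sum_y\chi_{j+1}(x,y)\le L^{2+4\kappa+o(1)}. \tag{5.5}$$

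**Lemma 5.2.** *If $j_0$ is large enough, then (5.1) holds at step $j$.*

*Proof.* For $j<j_0-1$ nothing is deleted. Otherwise fix $T\le T_j$, an index $t_0$ and an arc $\alpha$, and consider one of the laws in Proposition 4.1(5). We show that deletion has probability at most $L^{-\kappa+o(1)}$ under this law. Summing over $T$ and $t_0$ then bounds the left side of (5.1) by $m_jT_j^2L^{-\kappa+o(1)}M_j(\alpha)$, which suffices.

*Rule (R1).* One of the two chains ends with $m_j/2$ free steps. Condition on the other chain. By (5.5), at most $L^{2+6\kappa+o(1)}$ values of the remaining endpoint trigger the rule. By Lemma 5.1 these have total probability at most $L^{-4\kappa+o(1)}$.

For the other rules we may assume $j\ge j_0$. If $t\ge t_0+2$, then the law of $\gamma_t$ given all arcs of index at most $t-2$ is at most
$$9\sum_yK_j(\gamma_{t-2}^+,y)P_j^y\le L^{-d+o(1)}\sum_yP_j^y. \tag{5.6}$$
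The symmetric statement holds for $t\le t_0-2$.

*Rule (R2).* Let $s\le t-2$. If $t\ge t_0+2$ or $s\le t_0-2$, then (5.5) and (5.6) bound the collision probability by $L^{-6\kappa+o(1)}$. The only other possibility is $(s,t)=(t_0-1,t_0+1)$. In that case the probability is at most $9\chi_j(\alpha^-,\alpha^+)\le9L^{-2\kappa}$, because $\alpha$ survived (R1) at the previous step. Sum over the at most $T_j^2$ pairs.

*Rule (R3).* Append an extra arc $\gamma_{T+1}$ with law $P_j^{\sigma^+}$. The preceding argument did not use compatibility, so it applies to the pair $(s,T+1)$ for $s<T$. It gives $\mathbf E\zeta_j(\gamma_s,\sigma^+)\le L^{-2\kappa+o(1)}$. Apply Markov's inequality, sum over $s$, and treat the other end in the same way.

*Rule (R4).* If the rule applies, there are $r+1$ indices of equal parity whose arcs meet a common pair $(i,u)$, and these indices are either all at least $t_0$ or all at most $t_0$. Fix such indices and expose their arcs moving away from $t_0$. By (5.4), the first arc leaves at most $L^{2+\kappa+o(1)}$ choices of $(i,u)$. By (5.4) and (5.6), each later arc meets a given pair with conditional probability at most $L^{-9\kappa+o(1)}$. The total probability is at most
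$$T_j^{r+1}L^{2+\kappa-9\kappa r+o(1)}\le L^{-6+o(1)}.$$
∎

**Lemma 5.3.** *If $j_0$ is large enough, then level $j+1$ is a network.*

*Proof.* The bounds on $\pi_{j+1}$ follow from (5.2). Let $\eta_j$ be the supremum, over arcs $\gamma$ of level $j$, of the $P_j^{\gamma^-}$-measure of the arcs incompatible with $\gamma$. Then $\eta_j=0$ for $j\le j_0$.

Suppose $j\ge j_0$. Fix $\sigma=(\gamma_s)\in\Gamma_{j+1}$ with tail $x$, and sample $\sigma'=(\gamma'_t)$ from $P^x_{j+1}\le\vartheta_jF_j^x$. There are three ways for compatibility to fail.

- The first arcs are incompatible. This has probability at most $\vartheta_j\eta_j$.
- The arc $\gamma'_1$ collides with a given $\gamma_s$, $s\ge2$. This has probability at most $\vartheta_jL^{-\kappa}$, because $\sigma$ survived (R3).
- The arc $\gamma'_t$, $t\ge2$, collides with a given $\gamma_s$. By Proposition 4.1(3), the bound (5.6) also holds under $F_j^x$, so this has probability at most $L^{-6\kappa+o(1)}$.

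Both strings have length at most $T_j$, so $\eta_{j+1}\le\vartheta_j\eta_j+L_j^{-\kappa+o(1)}$. The same recursion holds at the earlier steps. Hence
$$\eta_{j+1}\le\tfrac32\sum_{i\ge j_0}L_i^{-\kappa+o(1)}\le\tfrac1{20}.$$
∎

The induction is complete, and the estimates above hold at every level.

### 5.3. Sparseness

Put $\delta_i=L_i^{-\kappa/2}$. Call $S\subset V$ *sparse* if
$$\|H_i\mathbf 1_S\|_\infty\le\delta_i\qquad\text{for all }i\ge j_0.$$
This condition plays the role of the separation property in [21].

**Lemma 5.4.** *If $j_0$ is large enough, then the set of vertices visited by any arc, of any level, is sparse.*

*Proof.* Fix $i\ge j_0$ and let $a_j=\sup_{\gamma\in\Gamma_j}\|H_i\ell_\gamma\|_\infty$. By Lemma 5.1, the entries of $H_i=K_iU_i$ are at most $L_i^{1-d+o(1)}$. Hence $a_j\le L_i^{2-d+o(1)}$ for $j\le i$.

For $j\ge i$, rule (R4) gives
$$a_{j+1}\le4ra_j+T_jL_j^{-\kappa}.$$
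Let $j_1$ be the first level for which $i$ is low. Since $j_1\le Ci$ and $(4r)^{Ci}=L_i^{o(1)}$, we get $a_j\le L_i^{-\kappa+o(1)}$ for $j\le j_1$.

Beyond $j_1$ we cannot afford a factor at each level, and we use compatibility instead. Let $a'_j$ be the supremum of $\|H_i(\ell_\gamma+\ell_{\gamma'})\|_\infty$ over compatible pairs of level $j$. Every arc has a compatible partner, so $a_j\le a'_j\le2a_j$.

Let $j\ge j_1$, and let $\sigma,\sigma'\in\Gamma_{j+1}$ be compatible. The concatenation $\bar\sigma\sigma'$ is a string of at most $2T_j$ arcs. By (R2) and the definition of compatibility, no two nonconsecutive arcs of this string collide. So each pair $(i,u)$ is met by at most two of its arcs, and if there are two then they are consecutive. Therefore
$$a'_{j+1}\le a'_j+2T_jL_j^{-\kappa}.$$
Summing over $j\ge j_1$ gives $\sup_ja_j\le L_i^{-\kappa+o(1)}\le\delta_i$. ∎

## 6. Exponential moments

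### 6.1. Proof of Theorems 1.2 and 1.6

A string is unlikely to visit a sparse set after its first arc, so the exponential moment changes very little from one level to the next. Only the interaction of the first two arcs needs separate treatment. We handle it with Hölder's inequality, at a summable cost in $\lambda$.

**Lemma 6.1.** *If $j_0$ is large enough, there is $\lambda>0$ such that*
$$P_j^x\big[e^{\lambda n(\gamma)}\big]\le2,\qquad\text{where }n(\gamma)=\sum_{z\in S}\ell_\gamma(z),$$
*for every sparse set $S$, every $x\in V$ and every $j\ge j_0$.*

*Proof.* Choose $\lambda_{j_0}>0$ with $\exp(2\lambda_{j_0}\prod_{i<j_0}T_i)\le21/20$, and put $\lambda_{j+1}=(1-\varepsilon_j)\lambda_j$. Define
$$\rho_j(x)=P_j^x\big[e^{\lambda_jn(\gamma)}-1\big].$$
We prove by induction that
$$\rho_j\le U_j\mathbf 1_S\qquad\text{and}\qquad\|\rho_j\|_\infty\le1/6. \tag{6.1}$$
The lemma then follows with $\lambda=\lambda_{j_0}/2$. At level $j_0$ we have $e^{\lambda_{j_0}n}-1\le\min\{n,1/20\}$, so (6.1) holds by Lemma 5.1.

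Assume (6.1) at level $j$. Since $S$ is sparse,
$$K_j\rho_j\le H_j\mathbf 1_S\le\delta_j. \tag{6.2}$$
Let $\mathbf E$ denote expectation under $F_j^x$. Set $X_t=e^{\lambda_{j+1}n(\gamma_t)}-1$ for $t\le\min(T,T_j)$, and $X_t=0$ otherwise. By (5.2),
$$\rho_{j+1}(x)\le\vartheta_j\,\mathbf E\Big[\prod_t(1+X_t)-1\Big]. \tag{6.3}$$
Proposition 4.1(3), together with (6.1) and (6.2), gives
$$\mathbf E[X_{t+1}\mid\mathcal F_t]\le\tfrac12,\qquad\mathbf E[X_{t+2}\mid\mathcal F_t]\le9\delta_j. \tag{6.4}$$
Thus $\mathbf E[\sum_{s>t}X_s\mid\mathcal F_t]\le\frac12+9T_j\delta_j\le\frac23$. Expand the product and integrate the factors from last to first, as in Khas'minskii's lemma. This yields
$$\mathbf E\Big[\prod_{s>t}(1+X_s)\,\Big|\,\mathcal F_t\Big]\le\sum_{k\ge0}(2/3)^k=3. \tag{6.5}$$
Since $\prod_t(1+X_t)-1=\sum_tX_t\prod_{s>t}(1+X_s)$, we obtain
$$\rho_{j+1}(x)\le3\vartheta_j\sum_t\mathbf EX_t\le10\,\mathcal G_j\rho_j(x)\le U_{j+1}\mathbf 1_S(x).$$
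This is the first half of (6.1).

For the second half, keep the first factor apart. By (6.5),
$$\mathbf E\Big[\prod_t(1+X_t)-1\Big]\le\rho_j(x)+3\sum_{t\ge2}\mathbf E[(1+X_1)X_t].$$
By (6.4), the terms with $t\ge3$ contribute at most $CT_j\delta_j$. For $t=2$, Hölder's inequality, the bound $\rho_j\le1$ and (6.2) give
$$\begin{aligned}
\mathbf E[(1+X_1)X_2]&\le3P_j^x\big[e^{\lambda_{j+1}n(\gamma)}\rho_j(\gamma^+)\big]\\
&\le3P_j^x\big[e^{\lambda_jn(\gamma)}\big]^{1-\varepsilon_j}\,P_j^x\big[\rho_j(\gamma^+)^{1/\varepsilon_j}\big]^{\varepsilon_j}\le6\delta_j^{\varepsilon_j}.
\end{aligned}$$
Since $\log(1/\delta_j)\asymp j^3$, both contributions are at most $Ce^{-cj}$. By (6.3),
$$\|\rho_{j+1}\|_\infty\le\vartheta_j\big(\|\rho_j\|_\infty+Ce^{-cj}\big).$$
Iterating from $j_0$ gives $\|\rho_{j+1}\|_\infty\le\frac32\big(\frac1{20}+C\sum_{i\ge j_0}e^{-ci}\big)\le\frac16$. ∎

*Proof of Theorems 1.2 and 1.6.* Fix $j_0$ large enough for the preceding lemmas. Let $\mathcal S$ be the family of infinite self-avoiding paths whose vertex sets are sparse. Let $\mu_{x,j}$ be the law of the loop erasure of the walk traced by an arc with law $P_j^x$.

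The space of finite or infinite self-avoiding paths from $x$ is compact under local convergence. Let $\mu_x$ be a subsequential weak limit of the $\mu_{x,j}$. Since $\sup_yK_j(x,y)\to0$, the measure $\mu_x$ is supported on infinite paths. Sparseness is a closed condition, so $\mu_x(\mathcal S)=1$ by Lemma 5.4.

For fixed sparse $S$, the function $S'\mapsto e^{\lambda|S\cap S'|}$ is lower semicontinuous. Lemma 6.1 bounds its integral against each $\mu_{x,j}$, $j\ge j_0$, by $2$. The same bound therefore holds for $\mu_x$. This proves Theorem 1.6, and integrating over $S$ proves Theorem 1.2. ∎

### 6.2. Undetectable trails

We use the standard fact that a recurrent graph has finitely supported functions $g_n$ with $g_n(o)=1$ and
$$\sum_{xy\in E}(g_n(x)-g_n(y))^2\le4^{-n}. \tag{6.6}$$

*Proof of Theorem 1.4.* Section 2 and Theorem 1.2 show that (1) implies (2).

Assume (2). On a finite set $B$, the marking $(\xi_v)$ has density $\int\prod_{v\in S\cap B}(1+a\xi_v)\,d\mu(S)$ with respect to the uniform marking. As in [21, Proposition 3.2], the second moment of this density is
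$$\iint(1+a^2)^{|S\cap S'\cap B|}\,d\mu(S)\,d\mu(S').$$
For small $a$, (1.1) bounds this uniformly in $B$. Along an exhaustion of $V$ the densities therefore form an $L^2$-bounded martingale, which gives (3).

Finally, suppose $G$ is recurrent, and put $f(v)=\sum_n\sum_{u\sim v}|g_n(u)-g_n(v)|$. By (6.6), $f\in\ell^2(V)$. On the other hand, $\sum_{v\in S}f(v)=\infty$ for every infinite self-avoiding path $S$ from $o$, since each $g_n$ contributes at least $1$. In a fixed enumeration of $V$, the series $\sum_vf(v)\xi_v$ converges almost surely for a uniform marking. It diverges to $+\infty$ almost surely when a trail with $a>0$ is present. Thus (3) fails. ∎

### 6.3. The XY model

The deduction below follows [1, 12].

*Proof of Theorem 1.5.* For phases $Y_{xy}=-Y_{yx}$, let $\langle\cdot\rangle^Y$ denote the model in $\Lambda$ with interaction $\beta\cos(\theta_x-\theta_y-Y_{xy})$. The inequality of Messager, Miracle-Solé and Pfister [19] states that
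$$\langle\cos\theta_o\rangle^Y\le\langle\cos\theta_o\rangle_{\Lambda,\beta}\qquad\text{for every }Y.$$
Rotating $\theta_o$ only changes $Y$, so also $|\langle e^{i\theta_o}\rangle^Y|\le\langle\cos\theta_o\rangle_{\Lambda,\beta}$.

Let the $\theta_x$ be independent and uniform in $\Lambda$, and zero outside. Set $Y_{xy}=\theta_x-\theta_y+\tau_{xy}$, where the $\tau_{xy}=-\tau_{yx}$ are independent with density proportional to $e^{\beta\cos\tau}$. The conditional law of $\theta$ given $Y$ is then $\langle\cdot\rangle^Y$.

Put $a=\mathbf E\cos\tau=1-O(1/\beta)$. Let $S_\Lambda$ be the set of oriented edges of $S$ up to its first exit from $\Lambda$, and define
$$\Phi(Y)=\int\prod_{xy\in S_\Lambda}a^{-1}e^{iY_{xy}}\,d\mu_o(S)=e^{i\theta_o}Z.$$
Here $Z$ depends only on $\tau$, and $\mathbf EZ=1$. In $\mathbf E|Z|^2$, an edge used by just one of the two paths contributes a factor $1$. An edge used by both contributes at most $a^{-2}$ in modulus. For large $\beta$, Theorem 1.6 and Jensen's inequality therefore give
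$$\mathbf E|Z|^2\le2^{2\log(1/a)/\lambda}\le1+C/\beta.$$
Conditional expectation minimizes mean square error, so
$$1-\mathbf E|\langle e^{i\theta_o}\rangle^Y|^2\le\mathbf E|\Phi(Y)-e^{i\theta_o}|^2=\mathbf E|Z|^2-1\le C/\beta.$$
This proves the first assertion. By Section 2, it also gives magnetization on transient quasi-transitive graphs.

For the converse we use the McBryan–Spencer bound [17]. For every real function $g$ supported in $\Lambda$,
$$\langle\cos\theta_o\rangle_{\Lambda,\beta}\le\exp\Big(-g(o)+\beta\sum_{xy\in E}\big[\cosh(g(x)-g(y))-1\big]\Big).$$
If $G$ is recurrent, take $g=ng_n$ with $g_n$ as in (6.6), and let $\Lambda$ contain its support. The right side tends to zero as $n\to\infty$. ∎

## 7. Further questions

1. Can Assumption 1.1 be weakened to the heat kernel bound $p_t(x,x)\le Ct^{-d/2}$ with $d>2$? Lemma 3.3 relies on the $\ell^1$ form of isoperimetry.
2. Our construction loses factors $L^{o(1)}$. For which $s$ does $|\partial A|\ge c|A|^{1/2}\log^s(1+|A|)$ imply EIT?
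3. Is the $O(N)$ model with $N\ge3$ magnetized at low temperature on every transient transitive graph? The correlation inequality used in Section 6.3 is not known in that setting.

## References

[1] E. Abbe, L. Massoulié, A. Montanari, A. Sly and N. Srivastava. Group synchronization on grids. *Math. Stat. Learn.* 1 (2018).

[2] E. Arias-Castro, E. J. Candès, H. Helgason and O. Zeitouni. Searching for a trail of evidence in a maze. *Ann. Statist.* 36 (2008).

[3] I. Benjamini, R. Pemantle and Y. Peres. Unpredictable paths and percolation. *Ann. Probab.* 26 (1998).

[4] I. Benjamini and O. Schramm. Oriented random walk on the Heisenberg group and percolation. arXiv preprint (2022).

[5] N. Berger and Y. Peres. Detecting the trail of a random walker in a random scenery. *Electron. J. Probab.* 18 (2013).

[6] R. Burioni, D. Cassi and A. Vezzani. Inverse Mermin–Wagner theorem for classical spin models on graphs. *Phys. Rev. E* 60 (1999).

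[7] F. Chen, L. Lovász and I. Pak. Lifting Markov chains to speed up mixing. *Proc. 31st ACM STOC* (1999).

[8] J. T. Cox and R. Durrett. Oriented percolation in dimensions $d\ge4$: bounds and asymptotic formulas. *Math. Proc. Cambridge Philos. Soc.* 93 (1983).

[9] H. Duminil-Copin, S. Goswami, A. Raoufi, F. Severo and A. Yadin. Existence of phase transition for percolation using the Gaussian free field. *Duke Math. J.* 169 (2020).

[10] P. Easo, F. Severo and V. Tassion. Counting minimal cutsets and $p_c<1$. arXiv preprint (2024).

[11] J. Fröhlich, B. Simon and T. Spencer. Infrared bounds, phase transitions and continuous symmetry breaking. *Comm. Math. Phys.* 50 (1976).

[12] C. Garban and T. Spencer. Continuous symmetry breaking along the Nishimori line. *J. Math. Phys.* 63 (2022).

[13] O. Häggström and E. Mossel. Nearest-neighbor walks with low predictability profile and percolation in $2+\varepsilon$ dimensions. *Ann. Probab.* 26 (1998).

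[14] K. M. Khanin, A. E. Mazel, S. B. Shlosman and Ya. G. Sinai. Loop condensation effects in the behavior of random walks. In *The Dynkin Festschrift*, Birkhäuser (1994).

[15] T. Leighton and S. Rao. Multicommodity max-flow min-cut theorems and their use in designing approximation algorithms. *J. ACM* 46 (1999).

[16] R. Lyons. Random walks and the growth of groups. *C. R. Acad. Sci. Paris* 320 (1995).

[17] O. A. McBryan and T. Spencer. On the decay of correlations in $SO(n)$-symmetric ferromagnets. *Comm. Math. Phys.* 53 (1977).

[18] F. Merkl and H. Wagner. Recurrent random walks and the absence of continuous symmetry breaking on graphs. *J. Stat. Phys.* 75 (1994).

[19] A. Messager, S. Miracle-Solé and C. Pfister. Correlation inequalities and uniqueness of the equilibrium state for the plane rotator ferromagnetic model. *Comm. Math. Phys.* 58 (1978).

[20] G. L. Miller, R. Peng and S. C. Xu. Parallel graph decompositions using random shifts. *Proc. 25th ACM SPAA* (2013).

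[21] J. Miller and Y. Peres. Uniformity of the uncovered set of random walk and cutoff for lamplighter chains. *Ann. Probab.* 40 (2012), 535–577.

[22] C. Thomassen. Isoperimetric inequalities and transient random walks on graphs. *Ann. Probab.* 20 (1992).

[23] W. Woess. *Random Walks on Infinite Graphs and Groups.* Cambridge University Press (2000).
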